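\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\s}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[On isoperimetric regions of lens spaces]{On isoperimetric regions of lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The isoperimetric problem is solved in every three-dimensional lens space: the solutions are geodesic balls, their complements, and tubes around shortest closed geodesics. The isoperimetric profile of $L(p,q)$ is obtained explicitly and does not depend on $q$. Also, the stable compact constant mean curvature surfaces immersed in the quotient of $\R^3$ by a screw motion are classified.
\end{abstract}

\maketitle

\section{Introduction}

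An isoperimetric region of a Riemannian manifold is one whose boundary has least area among all regions of the same volume. Its boundary has constant mean curvature and is stable under volume preserving variations, so the second variation is a natural tool to find these regions. Barbosa, do Carmo and Eschenburg \cite{BC,BCE} showed that the compact stable hypersurfaces of the simply connected space forms are the geodesic spheres. Later, Ritor\'e and Ros \cite{RR} studied stable surfaces in arbitrary three-dimensional space forms and solved the isoperimetric problem in the real projective $3$-space. Stability has also led to the solution in all the real projective spaces \cite{V2}, in some Berger spheres \cite{TU1} and, very recently, in the Heisenberg space \cite{EM} (see \cite{Ri}, \cite{R1} for more on this problem).

After the sphere and the projective space, the simplest spherical $3$-manifolds are the lens spaces $L(p,q)$. There the isoperimetric surfaces are expected to be geodesic spheres and flat tori, and the difficulty is to rule out surfaces of higher genus. Besides the case $p=2$ of \cite{RR}, this was proved by Viana \cite{V1} in two situations: for $p=3$, using the solution of the Willmore conjecture \cite{MN}, and for $p$ sufficiently large, by a compactness argument. To our knowledge, the remaining cases were open.

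In this paper we solve the problem for all $p$ and $q$. Given coprime integers $p\geq 2$ and $q$, the lens space $L(p,q)$ is the quotient of the unit sphere $\s^3\subset\C^2$ by the group $\Gamma$ generated by
\[
(z_1,z_2)\mapsto(e^{2\pi i/p}z_1,e^{2\pi iq/p}z_2).
\]
Its volume is $m=2\pi^2/p$. We call \emph{axis} the projection of a $\Gamma$-invariant great circle. The axes are the shortest closed geodesics, and have length $2\pi/p$. There are two of them if $q\not\equiv\pm1 \pmod p$, and infinitely many otherwise. Let $R_p$ be the unique solution in $(0,\pi/2)$ of
\begin{equation}\label{eq:radius}
R-\sin R\cos R+\frac{\sin^4R}{R-\sin R\cos R}=\frac{\pi}{p},
\end{equation}
and let $v_p=\pi(2R_p-\sin 2R_p)$ be the volume of a ball of radius $R_p$. Then $R_p<\pi/p$ and $v_p<m/2$ (see section 2). Our main result is the following.

\begin{theorem}\label{tm:lens}
Let $\Omega$ be a region of volume $v\in(0,m)$ in a lens space $L(p,q)$, $p\geq2$. Then, $\Omega$ is isoperimetric if and only if one of the following holds:
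\begin{enumerate}
\item $v\leq v_p$ and $\Omega$ is a geodesic ball.
\item $v_p\leq v\leq m-v_p$ and $\Omega$ is a tube around an axis.
\item $v\geq m-v_p$ and $\Omega$ is the complement of a geodesic ball.
\end{enumerate}
In case (2) the boundary of $\Omega$ has area $2\sqrt{v(m-v)}$.
\end{theorem}

Regions are sets of finite perimeter, identified when they differ by a null set. At the volume $v_p$ both balls and tubes are solutions. The theorem shows that the isoperimetric profile is the same for all $q$, although the manifolds $L(p,q)$ need not be homeomorphic.

When $p\to\infty$, the lens spaces rescaled around an axis subconverge to quotients of $\R^3$ by a screw motion. In these flat manifolds the compact \emph{embedded} constant mean curvature surfaces are described by the work of Korevaar, Kusner and Solomon \cite{KKS}. When the screw motion is a translation, Ros \cite{R2} proved that compact stable surfaces have genus at most one. We classify the stable immersions for every screw motion.

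\begin{theorem}\label{tm:screw}
Let $M$ be the quotient of $\R^3$ by a screw motion with non-zero translation part, and $\Phi:\Sigma\rightarrow M$ an immersion with constant mean curvature $H$ of a compact connected orientable surface. Then, $\Phi$ is stable if and only if $\Sigma$ is a round sphere, or a flat torus covered by a circular cylinder whose Laplacian has first positive eigenvalue at least $4H^2$.
\end{theorem}

We do not know whether all the stable surfaces of a lens space, and not only the isoperimetric ones, have genus at most one. From Theorem~\ref{tm:lens} we get a characterization of the Clifford torus, which for the antipodal group is due to Ritor\'e and Ros \cite{RR}:

\begin{corollary}\label{cor:clifford}
Let $\Omega\subset\s^3$ be a region with half the volume of $\s^3$, invariant under a non-trivial finite group of isometries acting freely. Then $\partial\Omega$ has area at least $2\pi^2$, with equality if and only if it is a minimal Clifford torus.
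\end{corollary}

Our test sections bear a resemblance to the scheme used by Torralbo and Urbano in \cite{TU2}, which goes back to Simons \cite{S}: take the normal component of a parallel field of a Euclidean space and sum over an orthonormal basis. These fields do not descend to a quotient. In Theorem~\ref{tm:screw} we sum before testing. This gives an invariant function, related to the one in \cite{BC}, whose second variation depends only on the genus. In Theorem~\ref{tm:lens} we test with the coordinates of a holomorphic map to $\s^2$. This is the balancing argument of Hersch \cite{H} and Yang and Yau \cite{YY}, and gives the upper bound of \cite{RR} for the Willmore energy in genus at least two. The new ingredient is a lower bound for the mean curvature that contradicts it. We obtain this bound by combining the symmetry of the isoperimetric profile with a differential inequality of the kind introduced by Bavard and Pansu \cite{BP}, and used together with the genus in \cite{HPRR}, \cite{R1}.

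\section{Preliminaries}

Let $M$ be an orientable $3$-manifold of constant curvature $c$, and $\Phi:\Sigma\rightarrow M$ an immersion of a compact connected orientable surface of genus $g$ and area $A$. Suppose that it has constant mean curvature $H$ with respect to a unit normal $N$. If $\sigma$ is the second fundamental form and $K$ the Gauss curvature, the Gauss equation gives two expressions for the Jacobi operator,
\[
L=\Delta+|\sigma|^2+2c=\Delta+4(H^2+c)-2K.
\]
We write $Q(f)=-\int_\Sigma fLf\,d\Sigma$ for the second variation in the direction $fN$. The immersion is \emph{stable} if $Q(f)\geq0$ whenever $\int_\Sigma f\,d\Sigma=0$. By the Gauss--Bonnet theorem,
\begin{equation}\label{eq:Q1}
Q(1)=-4(H^2+c)A-8\pi(g-1).
\end{equation}
We will use the following known results.
\begin{enumerate}
\item[(A)] If $g=0$, then $\Phi$ is totally umbilical (Hopf). If $g=1$ and $\Phi$ is stable, then $\Sigma$ is flat (Ritor\'e and Ros \cite{RR}).
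\item[(B)] In a compact Riemannian $3$-manifold of volume $m$ there are isoperimetric regions of every volume $v\in(0,m)$. Their boundaries are smooth, embedded and stable, with constant mean curvature, and they are connected if the Ricci curvature is positive. Their area $I(v)$ defines the \emph{isoperimetric profile}, which is continuous on $[0,m]$ and satisfies $I(0)=0$ and $I(m-v)=I(v)$ (see \cite{Ri}, \cite{R1}).
\end{enumerate}

In the rest of this section $M=L(p,q)$. The tube of radius $r\in(0,\pi/2)$ around an axis has volume $m\sin^2r$ and boundary area $m\sin2r$. So
\begin{equation}\label{eq:tubes}
I(v)\leq t(v):=2\sqrt{v(m-v)},\qquad 0\leq v\leq m.
\end{equation}
A ball of radius $R\in(0,\pi/2)$ in $\s^3$ has volume and boundary area
\[
v=\pi(2R-\sin2R),\qquad b(v)=4\pi\sin^2R.
\]
This defines $b$ on $(0,\pi^2)\supseteq(0,m)$, and we set $b(0)=0$. As $b'(v)=2\cot R$, the function $b$ is concave. For $R=3\pi/8$ we have $v>\pi^2/2$ and $b-2v=\pi(2+2\sqrt2-3\pi/2)>0$. Hence
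\begin{equation}\label{eq:b2v}
b(v)>2v,\qquad 0<v\leq\pi^2/2.
\end{equation}

To compare balls and tubes we write
\[
b(v)^2-t(v)^2=4v\,(\mu(v)-m),\qquad \mu(v)=v+\frac{b(v)^2}{4v}.
\]
If $x=b/(2v)$, then
\[
\mu'=1+2x\cot R-x^2=\bigl(\cot(R/2)-x\bigr)\bigl(\tan(R/2)+x\bigr),
\]
which is positive because $2v-b\tan(R/2)=4\pi(R-\sin R)>0$. Moreover $\mu(v)\to0$ as $v\to0$, and $\mu(m/2)>m$ by \eqref{eq:b2v}. So the equation $\mu(v)=m$, which is \eqref{eq:radius}, has a unique solution $v_p$, and $v_p<m/2$. Thus
\begin{equation}\label{eq:comparison}
b<t\quad\text{on }(0,v_p),\qquad b(v_p)=t(v_p),\qquad b>t\quad\text{on }(v_p,m).
\end{equation}
The identity
\[
4v\,(\mu-2\pi R)=16\pi^2\sin R\,(\sin R-R\cos R)
\]
shows that $\mu>2\pi R$, and so $R_p<\pi/p$. Each non-trivial element of $\Gamma$ moves every point of $\s^3$ a distance at least $2\pi/p$. Therefore all the balls of $M$ with radius at most $R_p$ are embedded, and
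\begin{equation}\label{eq:balls}
I(v)\leq b(v),\qquad 0\leq v\leq v_p.
\end{equation}

We will also need the inequality
\begin{equation}\label{eq:key}
(m-2v)^2+b(v)^2>2\pi\, b(v),\qquad 0\leq v\leq v_p.
\end{equation}
It is clear for $v=0$. For $0<v\leq v_p$ we have $m\geq\mu(v)>2v$, by \eqref{eq:b2v}. Also
\[
v=4\pi\int_0^R\sin^2s\,ds\leq\frac{4\pi}{\cos R}\int_0^R\sin^2s\cos s\,ds=\frac{b\tan R}{3}.
\]
Then \eqref{eq:key} follows from
\[
\begin{split}
(m-2v)^2+b^2&\geq(\mu-2v)^2+b^2=\mu^2>\frac{b^2}{2}+\frac{b^4}{16v^2}\\
&\geq b^2\Bigl(\frac12+\frac{9}{16}\cot^2R\Bigr)\geq\frac{b^2}{2\sin^2R}=2\pi b.
\end{split}
\]

Finally we consider the continuous function
\[
F=I^2-t^2,
\]
which satisfies $F\leq0$ and $F(m-v)=F(v)$. Let $\Omega$ be an isoperimetric region of volume $v$, let $\Sigma=\partial\Omega$, and take $N$ pointing into $\Omega$. The parallel surface at a small outward distance $s$ has area $A(s)$ and encloses a volume $V(s)$, with
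\[
V'(s)=A(s),\qquad A'(0)=2HA,\qquad A''(0)=4H^2A+Q(1).
\]
So the area of the parallel surfaces is a smooth function $a$ of their volume, with $a(v)=A$, $a'(v)=2H$ and $a''(v)=Q(1)/A^2$. As $a\geq I$, the function $\psi=a^2-t^2$ satisfies $\psi\geq F$ near $v$ and $\psi(v)=F(v)$. From \eqref{eq:Q1} we get
\begin{equation}\label{eq:support}
\psi'(v)=4\bigl(HA-(m-2v)\bigr),\qquad \psi''(v)=-\frac{16\pi(g-1)}{A}.
\end{equation}
These formulas have the following consequence.

\medskip

\emph{Suppose that no isoperimetric region with volume in $(\alpha,\beta)$ is bounded by a sphere. Then $F$ is concave on $[\alpha,\beta]$, and every isoperimetric region of volume $v\in(\alpha,\beta)$ satisfies}
\begin{equation}\label{eq:slope}
4\bigl(HA-(m-2v)\bigr)\geq\frac{F(v')-F(v)}{v'-v},\qquad v<v'\leq\beta.
\end{equation}

\medskip

In fact, if $F$ were not concave, there would be an interval $[v_-,v_+]\subset[\alpha,\beta]$ and an affine function $\ell$ such that $F-\ell$ vanishes at $v_\pm$ and is negative somewhere in between. For small $\varepsilon>0$, the function $F(v)-\ell(v)+\varepsilon(v-v_-)(v_+-v)$ would attain its minimum on $[v_-,v_+]$ at an interior point. There $\psi''\geq2\varepsilon$, which contradicts \eqref{eq:support} because $g\geq1$. Now \eqref{eq:slope} holds because $\psi'(v)$ is at least the right derivative of the concave function $F$ at $v$.

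\section{Proofs of the results}

\begin{proof}[Proof of Theorem~\ref{tm:lens}]
Let $\Omega$ be an isoperimetric region of volume $v$. Its boundary $\Sigma$ is connected and orientable, with genus $g$, area $A=I(v)$ and mean curvature $H$ with respect to the inner normal $N$. We denote by $\tilde\Sigma$ its preimage in $\s^3$, and distinguish three cases according to the genus.

\medskip

\noindent\textbf{First case}: $g=0$.

By (A), $\tilde\Sigma$ consists of $p$ disjoint congruent round spheres. Since two great spheres always meet, they bound balls of radius $R<\pi/2$. These balls have the same radius and disjoint boundaries, so they are disjoint. Hence $\Omega$ or its complement is an embedded geodesic ball. Its volume $\bar v\in\{v,m-v\}$ satisfies $b(\bar v)=I(\bar v)\leq t(\bar v)$, and then $\bar v\leq v_p$ by \eqref{eq:comparison}.

\medskip

\noindent\textbf{Second case}: $g=1$.

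By (A), $\Sigma$ is flat, so its principal curvatures are constants $\cot r$ and $-\tan r$, with $r\in(0,\pi/2)$. Each component of $\tilde\Sigma$ is then congruent to $\s^1(\sin r)\times\s^1(\cos r)$. If there are $k$ components, $A=km\sin2r$.

The Jacobian of the normal exponential map at distance $s$ in the direction of $N$ is
\[
(\cos s-\cot r\sin s)(\cos s+\tan r\sin s)=\frac{\sin(2r-2s)}{\sin2r},
\]
which vanishes at $s=r$ and $s=r-\pi/2$. Every point of $M$ is joined to $\Sigma$ by a minimizing normal geodesic, and this geodesic does not go beyond a focal point. Integrating on each side of $\Sigma$ we obtain
\[
v\le\frac A2\tan r,\qquad m-v\leq\frac A2\cot r.
\]
Their product gives $t(v)\leq A$. By \eqref{eq:tubes}, both are equalities, and their sum gives $A=m\sin2r$. So $k=1$, and the preimage of $\Omega$ is a $\Gamma$-invariant tube around a great circle. This means that $\Omega$ is a tube around an axis and $I(v)=t(v)$.

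\medskip

\noindent\textbf{Third case}: $g\geq2$.

Here we argue as in \cite{RR}. By Brill--Noether theory there is a non-constant holomorphic map $\phi:\Sigma\rightarrow\s^2\subset\R^3$ of degree $d\leq\lfloor(g+3)/2\rfloor\leq g$. Composing it with a M\"obius transformation, we can suppose that $\int_\Sigma\phi\,d\Sigma=0$ (see \cite{H}, \cite{YY}). If we identify $N$ with the unit vector $\phi$, the normal component of a parallel field $e\in\R^3$ is $\langle e,\phi\rangle N$, and it is an admissible test section. Summing over an orthonormal basis $\{e_1,e_2,e_3\}$ and using \eqref{eq:Q1}, the stability of $\Sigma$ gives
\[
0\leq\sum_{i=1}^3Q(\langle e_i,\phi\rangle)=\int_\Sigma|\nabla\phi|^2d\Sigma+Q(1)=8\pi(d-g+1)-4(1+H^2)A.
\]
Therefore
\begin{equation}\label{eq:willmore}
(1+H^2)A\leq2\pi.
\end{equation}

\medskip

To summarize the three cases, consider the closed set
\[
Z=\{v\in[0,v_p]\,|\,I(v)=b(v)\},
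\]
which contains $0$. If $g=0$, then $v\in Z$ or $m-v\in Z$. If $g=1$, then $v\geq v_p$, by \eqref{eq:comparison} and \eqref{eq:balls}. Consequently,

\medskip

\emph{every isoperimetric region with volume in $(0,v_p)\setminus Z$ satisfies \eqref{eq:willmore}.}

\medskip

We first prove that $v_p\in Z$. Suppose that $v_0=\max Z$ is less than $v_p$. No isoperimetric region with volume in $(v_0,m-v_0)$ is bounded by a sphere. Given an isoperimetric region of volume $v\in(v_0,v_p)$, we can therefore apply \eqref{eq:slope} with $v'=m-v$. As $F(m-v)=F(v)$, we get
\begin{equation}\label{eq:lower}
HA\geq m-2v>0.
\end{equation}
Together with \eqref{eq:willmore}, this implies
\begin{equation}\label{eq:contradiction}
(m-2v)^2+I(v)^2\leq(1+H^2)A^2\leq2\pi I(v).
\end{equation}
Letting $v\to v_0$ and using that $I(v_0)=b(v_0)$, we contradict \eqref{eq:key}. Hence $v_p\in Z$.

Next we prove that $Z=[0,v_p]$. Otherwise, let $(\alpha,\beta)$ be a component of $[0,v_p]\setminus Z$, so that $\beta\in Z$, and let $R$ be the radius of the ball of volume $\beta$. The function $G=b^2-t^2$ satisfies $F\leq G$ on $(\alpha,\beta)$ and $F(\beta)=G(\beta)$. For each $v\in(\alpha,\beta)$ we choose an isoperimetric region of volume $v$. From \eqref{eq:slope} with $v'=\beta$,
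\[
4\bigl(HA-(m-2v)\bigr)\geq\frac{G(\beta)-G(v)}{\beta-v}.
\]
When $v\to\beta$, the area $A$ tends to $b(\beta)=4\pi\sin^2R$, and the right hand side tends to $4\bigl(b(\beta)\cot R-(m-2\beta)\bigr)$. So $\liminf H\geq\cot R>0$ and
\[
\liminf_{v\to\beta}\,(1+H^2)A\geq4\pi,
\]
which contradicts \eqref{eq:willmore}. Thus $I=b$ on $[0,v_p]$.

By the first case, no isoperimetric region with volume in $(v_p,m-v_p)$ is bounded by a sphere. So $F$ is concave on $[v_p,m-v_p]$. It is non-positive, and it vanishes at the endpoints because $I(v_p)=b(v_p)=t(v_p)$. Hence $F=0$ on this interval, and we have obtained that
\[
I(v)=
\begin{cases}
b(v), & 0\leq v\leq v_p,\\
t(v), & v_p\leq v\leq m-v_p,\\
b(m-v), & m-v_p\leq v\leq m.
\end{cases}
\]
In particular, the regions in (1), (2) and (3) are isoperimetric.

Conversely, let $\Omega$ be any isoperimetric region. By the first two cases it is enough to prove that $g\leq1$, and passing to the complement we can suppose that $v\leq m/2$. We use the functions $a$ and $\psi$ associated to $\Omega$ in section 2.

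When $v<v_p$, we have $a\geq b$ near $v$, with equality at $v$. So $2H=a'(v)=b'(v)$, and $(1+H^2)A=4\pi$. Then \eqref{eq:willmore} fails and $g\leq1$.

When $v>v_p$, the function $\psi$ has a local minimum at $v$, because $\psi\geq F=0$ near $v$ and $\psi(v)=0$. So $\psi''(v)\geq0$, and \eqref{eq:support} gives $g\leq1$.

Finally, when $v=v_p$, we have $\psi(v_p)=0$ and $\psi\geq0$ to the right of $v_p$. So $\psi'(v_p)\geq0$, which is \eqref{eq:lower}. If $g\geq2$, then \eqref{eq:contradiction} would hold at $v_p$, contradicting \eqref{eq:key}. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:screw}]
Round spheres are stable. On a flat torus we have $L=\Delta+4H^2$, so it is stable exactly when the first positive eigenvalue of its Laplacian is at least $4H^2$.

For the converse, we take the origin of $\R^3$ on the axis of the screw motion, and an orthonormal basis $\{e_1,e_2,e_3\}$ with $e_3$ along this axis. Using local lifts of $\Phi$ to $\R^3$, and denoting tangential components by $\top$, we define
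\[
\nu=\langle e_3,N\rangle,\quad T=e_3^{\top},\quad w=\sum_{i=1}^2\langle\Phi,e_i\rangle\langle e_i,N\rangle,\quad Y=\sum_{i=1}^2\langle\Phi,e_i\rangle e_i^{\top}.
\]
The sums do not depend on the orthonormal basis of $e_3^\perp$, so these four objects are globally defined on $\Sigma$. If $S=-dN$ is the shape operator and $X$ is tangent to $\Sigma$, differentiation gives
\begin{align*}
\nabla\nu&=-ST, & \nabla_XT&=\nu SX,\\
\nabla w&=-SY-\nu T, & \nabla_XY&=X-\langle X,T\rangle T+wSX.
\end{align*}
We put $h=1+\nu^2$. As $|T|^2=1-\nu^2$, it follows that
\[
\dv T=2H\nu,\qquad \dv Y=h+2Hw,\qquad T(w)=Y(\nu)-\nu(1-\nu^2).
\]
In particular the function
\[
f=h+2Hw
\]
has zero mean, which also shows that $H\neq0$. We take $fN$ as test section and compute the three terms of $Q(f)$.

By the Codazzi equation $S$ is divergence free, and so
\[
L\nu=0,\qquad Lw=-2Hh-2T(\nu).
\]
From these formulas we obtain
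\begin{align}
-wLw&=\dv\bigl(2w\nu T+(1-\nu^2)Y\bigr)-(1-\nu^2)^2,\label{eq:ww}\\
-hLw&=\dv\bigl((2\nu+\tfrac23\nu^3)T\bigr)+2H(1+\tfrac13\nu^4).\label{eq:hw}
\end{align}
Multiplying $L\nu=0$ by $\nu^3$ and integrating, we get $3\int_\Sigma\nu^2|\nabla\nu|^2d\Sigma=\int_\Sigma|\sigma|^2\nu^4d\Sigma$. Hence, if $P(\nu)=1+2\nu^2-\frac13\nu^4$,
\begin{equation}\label{eq:hh}
Q(h)=\int_\Sigma\bigl(4\nu^2|\nabla\nu|^2-|\sigma|^2h^2\bigr)d\Sigma=-\int_\Sigma|\sigma|^2P(\nu)\,d\Sigma.
\end{equation}
Since $2(1+\frac13\nu^4)-(1-\nu^2)^2=P(\nu)$, the equations \eqref{eq:ww}, \eqref{eq:hw} and \eqref{eq:hh} imply that
\[
Q(f)=\int_\Sigma(4H^2-|\sigma|^2)P(\nu)\,d\Sigma=2\int_\Sigma KP(\nu)\,d\Sigma.
\]

The mean value of $P(x_3)$ on $\s^2$ is $8/5$. So the product of $P(x_3)-8/5$ and the area form of $\s^2$ is $d\omega$ for some $1$-form $\omega$. By averaging, we can take $\omega$ invariant under the rotations around $e_3$. The Gauss map of $\Sigma$ is defined up to these rotations, so $N^*\omega$ is a global $1$-form on $\Sigma$, and $d(N^*\omega)=K\,(P(\nu)-8/5)\,d\Sigma$. The theorems of Stokes and Gauss--Bonnet now give
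\[
Q(f)=\frac{16}{5}\int_\Sigma K\,d\Sigma=\frac{64\pi}{5}(1-g).
\]
Therefore, if $\Phi$ is stable, $g\leq1$. By (A), $\Sigma$ is a round sphere or a flat torus. In the latter case its principal curvatures are $2H$ and $0$, so it is covered by a circular cylinder.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clifford}]
The group contains a cyclic subgroup of order $p\geq2$, and the quotient of $\s^3$ by this subgroup is isometric to a lens space $L(p,q)$. The projection of $\Omega$ has volume $m/2\in(v_p,m-v_p)$. By Theorem~\ref{tm:lens} its boundary has area at least $m=2\pi^2/p$, with equality exactly for the tubes of radius $\pi/4$ around the axes. The result follows by lifting to $\s^3$.
\end{proof}

\end{document}
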